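\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[a4paper,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EB}{\mathbf{E}}
\newcommand{\PB}{\mathbf{P}}
\newcommand{\Cs}{\mathscr{C}}
\newcommand{\Es}{\mathscr{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\TV}{\operatorname{TV}}

\begin{document}
\title{Super--critical random initial conditions for the Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the viscous Burgers equation on the $d$--dimensional torus for Gaussian initial conditions that are rougher, by a positive power, than the critical space $\Cs^{-1}$. Global smooth solutions, measurable with respect to the datum, exist for every regularity above $-\min\{\frac52,\frac{3d+5}8\}$, without smallness or renormalization. The threshold is sharp for $d\geq5$, and white noise is admissible exactly when $d\leq4$. We compute the short time exponent of the solutions, which differs from that of the heat equation. Independence from the approximation is proved for a residual set of spectra and is left open for pure power laws.
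\end{abstract}
\maketitle

\section{Introduction}

This paper shows that a random initial condition can take a semi--linear parabolic equation beyond the barrier set by scaling, and it locates the barrier that comes next. The equation is
\begin{equation}\label{e:burgers}
  \partial_t u=\Delta u-u\,\partial_x u
  \qquad\text{on }\T^d,\quad d\geq2,
\end{equation}
where $x$ is the first coordinate. Its critical H\"older--Besov space is $\Cs^{-1}$.

Randomization of the datum goes back to Bourgain \cite{Bou} and to Burq and Tzvetkov \cite{BT}. Bl\"omker, Cannizzaro and Romito \cite{BCR} examined its reach for parabolic problems. They solved the one--dimensional version of \eqref{e:burgers} for logarithmically sub--critical data, and asked whether the law of the datum may be supported on super--critical spaces. Their method gives no such result, because randomization does not break the scaling. The probabilistic scaling of \cite{DNY} points to the same barrier. The data of \cite{NPS} are super--critical in the Sobolev scale, but after randomization they are sub--critical in the H\"older scale.

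Since then, the whole sub--critical range has been covered for a large class of equations by Chevyrev and Mirsajjadi \cite{CM1,CM2}, following work on the Yang--Mills heat flow such as \cite{CC}. For reaction--diffusion equations, critical data are treated in \cite{GRZ,CD} with a logarithmically vanishing coupling. Super--critical data appear in \cite{HLR,PY}, with an amplitude or a coupling that vanishes with the regularization. In the last four works the field that emerges from the initial layer is Gaussian. We know of no earlier construction of a non--linear solution, at fixed coupling, from an isotropic Gaussian datum that is strictly super--critical in the H\"older scale.

Let $-\sigma$ be the regularity of the datum, so that super--critical means $\sigma>1$. Our results answer the following questions.
\begin{enumerate}
\item\textbf{Can the datum be super--critical?}
Yes, in every dimension $d\geq2$. Global smooth solutions that attain the datum exist for
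\[
  \sigma<\sigma_d:=\min\Bigl\{\frac52,\frac{3d+5}8\Bigr\},
\]
at every amplitude (Theorem~\ref{t:exist}). This includes white noise in dimensions three and four.

\item\textbf{Where is the true barrier?}
For $d\geq5$ it lies at $\sigma=\frac52$, one and a half derivatives beyond scaling. At that value the regularized solutions lose all dependence on $x$ instantaneously (Theorem~\ref{t:sharp}). We do not know whether $\sigma_d$ is optimal for $d=2,3,4$.

\item\textbf{Is the solution a perturbation of the linear evolution?}
No. As $t\downarrow0$ its variance is $t^{-(1+2\sigma)/3+o(1)}$, while that of $\e^{t\Delta}u_0$ is of the larger order $t^{-\sigma}$. Subtracting the linear evolution makes the solution more singular.

\item\textbf{Does the limit need renormalization, or new randomness?}
Neither. Classical solutions of the unmodified equation converge in probability along subsequences, and each limit is a function of the datum.

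\item\textbf{Is the limit unique?}
Here our answer is partial. If the spectrum has infinitely many polynomial gaps, all regularizations converge to the same solution (Theorem~\ref{t:unique}). This holds for a residual set of spectra, and it gives well--posedness for Gaussian measures of every regularity $-\sigma\in(-\sigma_d,-1)$. For pure power laws, white noise included, we do not prove that different subsequences have the same limit.

\item\textbf{What replaces the fixed point argument?}
A bootstrap between the size of the solution and the regularity of its derivative with respect to the datum. The new point is that this derivative stays H\"older regular in mean square although the Reynolds number diverges at small scales.
\end{enumerate}

Several ingredients are borrowed. Oleinik's one--sided bound was used in several dimensions by Escobedo, V\'azquez and Zuazua \cite{EVZ}. The spectral gap inequality replaces diagrams in \cite{LOTT,CM2}, and it is combined with a comparison principle in \cite{CD}. The compactness argument is that of Da Prato, Malliavin and Nualart \cite{DMN}, and the mirror coupling is that of \cite{LR}. Section~\ref{s:beyond} rests on mixing by a shear flow, for which a probabilistic approach is given in \cite{CZD}.

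\section{The main results}

\subsection{Setting of the problem}

Let $\T=\R/\Z$. We write $z=(x,y)\in\T\times\T^{d-1}$, $k=(k_1,k_\perp)\in\Z^d$ and $e_k(z)=\e^{2\pi\im k\cdot z}$. A bar over a function of $z$ denotes its average in $x$, and a hat its Fourier coefficients. The data are those of \cite{BCR}.

\begin{assumption}\label{a:data}
The initial condition is
\[
  u_0=\sum_{k\neq0}\phi_k\xi_ke_k .
\]
The $\xi_k$ are standard complex Gaussian variables, independent except for the relation $\xi_{-k}=\overline{\xi_k}$. The weights satisfy $\phi_{-k}=\overline{\phi_k}$ and
\begin{equation}\label{e:weights}
  |\phi_k|\leq\lambda|k|^\theta,\qquad\text{with }\ \sigma:=\theta+\tfrac d2>1 .
\end{equation}
\end{assumption}

The number $\lambda>0$ is arbitrary. We call the datum \emph{non--degenerate} if $\inf_{k\neq0}|\phi_k||k|^{-\theta}>0$. For every $\epsilon>0$ we have $u_0\in\Cs^{-\sigma-\epsilon}$ a.\,s. If $\sum|\phi_k|^2|k|^{-2\sigma}=\infty$, and in particular for non--degenerate data, then $u_0\notin\Cs^{-\sigma+\epsilon}$ a.\,s. See \cite[Section 4.3]{BCR} for both facts.

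A \emph{regularization} is a sequence $u_0^n=\sum\phi_k^n\xi_ke_k$ whose weights satisfy Assumption~\ref{a:data} with the same $\lambda$ and $\theta$, decay rapidly in $k$ for each $n$, and converge to $\phi_k$ for each $k$. After enlarging $\lambda$, this covers all smooth mollifiers and all Fourier truncations. We denote by $u^n$ the classical solution of \eqref{e:burgers} with datum $u_0^n$, and by $\Es$ the Fr\'echet space $C^\infty((0,\infty)\times\T^d)$. For a random variable $F$ we set $[F]_p=(\E|F|^p)^{1/p}$.

\subsection{Statements}

\begin{theorem}\label{t:exist}
Let $\sigma<\sigma_d$. For every regularization, each subsequence of $(u^n)$ has a further subsequence that converges in probability in $\Es$. Every limit $u$ has the following properties.
\begin{enumerate}
\item It is a smooth solution of \eqref{e:burgers} on $(0,\infty)\times\T^d$, measurable with respect to $u_0$.
\item Almost surely, $u(t)\to u_0$ in $H^{-d-3}$ as $t\downarrow0$.
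\item For all $p<\infty$ and $\epsilon>0$, we have $[u(t,z)]_p\lesssim t^{-(1+2\sigma)/6-\epsilon}$ for $t\leq1$. If the datum is non--degenerate, then
\[
  \E[u(t,z)^2]=t^{-\frac{1+2\sigma}3+o(1)}\qquad\text{as }t\downarrow0 .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:unique}
Let $\sigma<\sigma_d$. There is $\Gamma=\Gamma(d,\sigma)>1$ such that, if
\begin{equation}\label{e:gap}
  \liminf_{N\to\infty}\sum_{N<|k|\leq N^\Gamma}|\phi_k|^2=0,
\end{equation}
then the whole sequence $u^n$ converges in probability in $\Es$, and the limit does not depend on the regularization.
\end{theorem}

\begin{theorem}\label{t:sharp}
Let the datum be non--degenerate, with $\theta\leq0$ and $\sigma\geq\frac52$. Then, for every regularization, $u^n\to\e^{t\Delta}\bar u_0$ in probability in $\Es$. In particular the limit does not attain the datum $u_0$.
\end{theorem}

For $d\geq5$ the value $\sigma=\frac52$ corresponds to $\theta\leq0$, so Theorem~\ref{t:sharp} shows that $\sigma_d$ cannot be increased. White noise has $\theta=0$ and $\sigma=\frac d2$. Its solutions have variance $t^{-4/3+o(1)}$ for $d=3$ and $t^{-5/3+o(1)}$ for $d=4$, and it is lost for $d\geq5$. For $d=2$ it satisfies \eqref{e:weights} with any $\theta>0$, so existence holds there too.

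\begin{remark}
Give the weights satisfying \eqref{e:weights} the product topology. Condition \eqref{e:gap} defines a dense $G_\delta$ set, and so does the condition $\sum|\phi_k|^2|k|^{-2\sigma}=\infty$. Thus Theorem~\ref{t:unique} applies to a generic spectrum, and a generic spectrum has regularity exactly $-\sigma$. For an explicit example, take $\phi_k=|k|^\theta$ outside a sufficiently sparse sequence of shells $N<|k|\leq N^\Gamma$, and $\phi_k=\e^{-|k|}|k|^\theta$ on those shells.
\end{remark}

\begin{remark}
Some selection of the solution is unavoidable when $\sigma>1$ (compare \cite{Dix}). If $p_t$ is the heat kernel of $\T$, then $-2\partial_x\log(1+p_t(x))$ is a non--zero solution of \eqref{e:burgers} that tends to $0$ in $\Cs^{-\sigma}$ as $t\downarrow0$.
\end{remark}

\subsection{The general strategy}

The following heuristic is not used in the proofs. At time $t$, diffusion has averaged the datum over a distance $\sqrt t$ in the variables $y$. If the solution has size $U$, transport has averaged it over a distance $\ell=tU$ in the variable $x$. The average of $u_0$ over such a tube has variance $\ell^{-1}t^{1/2-\sigma}$. Equating this with $U^2$ gives
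\[
  \ell=t^{\frac{5-2\sigma}6},\qquad U=t^{-\frac{1+2\sigma}6}.
\]
When $\sigma>1$ we have $\ell\gg\sqrt t$, so perturbation theory around the heat equation fails. But $\ell\to0$ as long as $\sigma<\frac52$, so the large scales of the datum should survive. Balances of this kind are familiar from random field interfaces \cite{GM} and driven diffusive systems \cite{HK}.

To make this rigorous, we observe that the derivative of the solution with respect to the datum is the transition kernel of a diffusion. Its component in $y$ is a free Brownian motion, and its component in $x$ is an order preserving flow. A bound of size $K$ on the solution therefore gives a bound of size $\sqrt K$ on the derivative. The Gaussian Poincar\'e inequality and Oleinik's bound convert this back into a bound on the solution, and we obtain $K\lesssim1+\sqrt K$. No smallness is needed to close such an inequality.

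\subsection{A short summary on Gaussian estimates}

Suppose that only finitely many $\phi_k$ are non--zero. Let $F$ be a Lipschitz $C^1$ function of $u_0$, whose derivative in the direction $h$ is $\int h\psi\,dz$. Let $\Lambda\subset\Z^d\setminus\{0\}$ be symmetric, and let $\E_\Lambda$ be the expectation over the variables $(\xi_j)_{j\in\Lambda}$ only. For $p\geq2$, the Gaussian Poincar\'e inequality \cite[Theorem 2.2]{Pis} gives
\begin{equation}\label{e:poincare}
  [F-\E_\Lambda F]_p\leq C_p\Bigl[\Bigl(\sum_{j\in\Lambda}|\phi_j|^2|\hat\psi(j)|^2\Bigr)^{\frac12}\Bigr]_p .
\end{equation}
The square root is at most $\lambda\|\psi\|_{\dot H^\theta}$, where $\|\psi\|_{\dot H^\vartheta}^2=\sum_{j\neq0}|j|^{2\vartheta}|\hat\psi(j)|^2$. We also recall that, for $0<\vartheta<1$,
\begin{equation}\label{e:slobo}
  \|\psi\|_{\dot H^\vartheta}^2
  =c_{d,\vartheta}\int_{\R^d}\|\psi(\cdot+\delta)-\psi\|_{L^2}^2\,\frac{d\delta}{|\delta|^{d+2\vartheta}} .
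\end{equation}

\section{The deterministic argument}

\subsection{The one--sided bound}

For smooth data, \eqref{e:burgers} has a unique global smooth solution. It satisfies the maximum principle and the identity $\frac d{dt}\|u\|_{L^2}^2=-2\|\nabla u\|_{L^2}^2$. The $L^1$ distance between two solutions is non--increasing in time. Set
\[
  M(t,y)=\sup_{x\in\T}|u(t,x,y)|.
\]

\begin{lemma}\label{l:oleinik}
We have $\bar u(t)=\e^{t\Delta}\bar u_0$ and $|u-\bar u|\leq1/t$. If $\T$ is divided into consecutive intervals $I_j$ of equal length $\ell$, then
\begin{equation}\label{e:grid}
  M(t,y)\leq\max_j\frac1\ell\Bigl|\int_{I_j}u(t,x,y)\,dx\Bigr|+\frac{2\ell}t .
\end{equation}
\end{lemma}

\begin{proof}
The nonlinearity has zero average in $x$, which gives the first claim. The function $w=\partial_xu$ solves $\partial_tw+u\partial_xw+w^2=\Delta w$, so $w\leq1/t$ by comparison. By periodicity, the oscillation of $u$ in $x$ is then at most $1/t$. Moreover, on $I_j$ the function $u$ is at most its average over $I_{j-1}$ plus $2\ell/t$, and at least its average over $I_{j+1}$ minus $2\ell/t$.
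\end{proof}

\begin{lemma}\label{l:tight}
For any $\sigma$ and any regularization, the sequence $u^n$ is tight in $\Es$. A subsequence converges in probability in $\Es$ as soon as $\hat u^n(t,k)$ converges in probability along it for all $k$ and all rational $t\in(0,1]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:oleinik}, $\E\|u^n(t)\|_{L^\infty}\leq t^{-1}+\lambda\sum_{k\neq0}|k|^\theta\e^{-4\pi^2t|k|^2}$. The maximum principle and interior parabolic estimates give tightness. The solutions of \eqref{e:burgers} form a closed subset of $\Es$. The countably many functionals in the statement are continuous, and they separate solutions by forward uniqueness. Hence they generate the topology of every compact set of solutions.
\end{proof}

By this lemma and the $L^1$ contraction, we may replace $u_0^n$ with a Fourier truncation at expected $L^1$ distance at most $1/n$. From now on, each $\phi^n$ has finite support.

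\subsection{The dual equation}

The derivative of $u$ with respect to $u_0$ in the direction $h$ solves $\partial_tv+\partial_x(uv)=\Delta v$ with $v(0)=h$. Fix $t>0$ and a test function $\varphi$, and let $\psi$ solve
\[
  \partial_s\psi+u\,\partial_x\psi+\Delta\psi=0\quad\text{for }0\leq s<t,\qquad\psi(t)=\varphi .
\]
Then the derivative of $\int u(t)\varphi\,dz$ in the direction $h$ is $\int h\psi_0\,dz$, where $\psi_0=\psi(0)$.

Let $(\beta,B)$ be a Brownian motion in $\R\times\R^{d-1}$ with generator $\Delta$, independent of the datum. We write $\EB$ and $\PB$ for its expectation and probability. Put $Y_s=y+B_s$, and let $\Phi_s(x)$ solve
\[
  \Phi_s(x)=x+\int_0^su(r,\Phi_r(x),Y_r)\,dr+\beta_s .
\]
Then
\begin{equation}\label{e:fk}
  \psi_0(x,y)=\EB\,\varphi(\Phi_t(x),Y_t).
\end{equation}
The same formula, with the process started at time $s$, represents $\psi(s)$. By approximation, all of this holds for bounded $\varphi$.

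For each Brownian path, $\Phi_s$ is an increasing diffeomorphism of $\R$ that commutes with integer translations, and
\begin{equation}\label{e:disp}
  \sup_x|\Phi_s(x)-x-\beta_s|\leq R_s:=\int_0^sM(r,Y_r)\,dr .
\end{equation}

To compare two starting points $y$ and $y+\delta$ we use the mirror coupling. Let $S$ be the first time at which $Y$ hits the hyperplane bisecting these two points. Let $Y'$ be the reflection of $Y$ in that hyperplane up to time $S$, and let $Y'=Y$ afterwards. Then $Y'$ is a Brownian motion started at $y+\delta$, and $\PB[S>s]\leq|\delta|/\sqrt s$. Consequently
\begin{equation}\label{e:mirror}
  \EB\,S^{\gamma}\lesssim|\delta|^{2\gamma}\quad\text{for }0<\gamma<\tfrac12,
  \qquad\qquad\EB|Y_t-Y_t'|=|\delta| ,
\end{equation}
where the last identity holds because $|Y-Y'|$ is a martingale. Primes denote objects built from $Y'$ and from the same $\beta$. We write $P_t$ for the heat semigroup in $y$.

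\begin{lemma}\label{l:dual}
Let $\varphi(x,y)=f(x)g(y)$, with $f$ of bounded variation and $g$ continuous. Put $c_f=(2\|f\|_{L^\infty}\TV(f))^{1/2}$, and let $\|\cdot\|$ be the norm of $L^2(\T)$ in the variable $x$.
\begin{enumerate}
\item We have $\|\psi_0(\cdot,y)\|\leq\EB\bigl[\|f\circ\Phi_t\|\,|g(Y_t)|\bigr]$. If $f$ vanishes outside an interval of length $\ell$, then $\|f\circ\Phi_t\|\leq\|f\|_{L^\infty}(\ell+2R_t)^{1/2}$.
\item For $\delta\in\R$,
\[
  \|\psi_0(\cdot+\delta,y)-\psi_0(\cdot,y)\|\leq c_f|\delta|^{\frac12}P_t|g|(y).
\]
\item For $\delta\in\R^{d-1}$,
\begin{multline*}
  \|\psi_0(\cdot,y+\delta)-\psi_0(\cdot,y)\|
  \leq c_f\,\EB\bigl[(R_{S\wedge t}+R'_{S\wedge t})^{\frac12}|g(Y_t)|\bigr]\\
  +\EB\bigl[\|f\circ\Phi_t'\|\,|g(Y_t)-g(Y'_t)|\bigr].
\end{multline*}
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{e:fk} and \eqref{e:disp}. The second holds because $f\circ\Phi_t$ has the same supremum and the same total variation as $f$.

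For the third, write the difference, up to a sign, as
\[
  \EB\bigl[(f\circ\Phi_t-f\circ\Phi'_t)\,g(Y_t)+f\circ\Phi_t'\,(g(Y_t)-g(Y'_t))\bigr].
\]
Let $s=S\wedge t$. The two flows solve the same equation between the times $s$ and $t$. Hence $\Phi_t=\Psi\circ\Phi_s$ and $\Phi'_t=\Psi\circ\Phi'_s$ with the same increasing diffeomorphism $\Psi$. The function $q=f\circ\Psi$ has the same supremum and total variation as $f$.

A point $b$ lies between $\Phi_s(x)$ and $\Phi'_s(x)$ exactly when $x$ lies between $\Phi_s^{-1}(b)$ and $(\Phi'_s)^{-1}(b)$. By Fubini's theorem and \eqref{e:disp},
\begin{align*}
  \int_\T|q\circ\Phi_s-q\circ\Phi'_s|\,dx
  &\leq\int_\T|\Phi_s^{-1}(b)-(\Phi'_s)^{-1}(b)|\,|Dq|(db)\\
  &\leq\TV(f)\,(R_s+R'_s).
\end{align*}
Interpolation with the bound $2\|f\|_{L^\infty}$ in $L^\infty$ completes the proof.
\end{proof}

The map $\Psi$ may stretch distances by a very large factor, but it does not enter the estimate. This is why the Reynolds number plays no role.

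\section{Stochastic estimates}\label{s:stoch}

In this section $\sigma<\sigma_d$, and the weights satisfy \eqref{e:weights} and have finite support. All constants are uniform over such weights. The condition $\sigma<\sigma_d$ is exactly what allows us to fix a number $a$ with
\begin{equation}\label{e:a}
  2\theta_+<a<\frac{5-2\sigma}3 ,
\end{equation}
where $\theta_+=\max\{\theta,0\}$. Note that $0<a<1$.

The law of $u$ is invariant under translations in space, and $\int u\,dz=0$. Hence $\E u(t,z)=0$, and the law of $M(t,y)$ does not depend on $y$.

\subsection{Size of the solution}

\begin{proposition}\label{p:apriori}
For every $p<\infty$ and $t\in(0,1]$, we have $[M(t,y)]_p\lesssim t^{\frac a2-1}$.
\end{proposition}

\begin{proof}
We may assume that $p\geq2$ is so large that $a(3+\frac2p)\leq5-2\sigma$. Put
\[
  K=\sup_{0<t\leq1}t^{1-\frac a2}[M(t,y)]_p,\qquad Q=(1+K)^{\frac12}.
\]
The maximum principle shows that $K<\infty$. Implicit constants in this proof do not depend on $K$. For each fixed Brownian path and each $s\leq1$,
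\begin{equation}\label{e:R}
  [R_s]_p+[R'_s]_p\lesssim Ks^{\frac a2}.
\end{equation}

Fix $t\leq1$ and $\ell\in[\frac12t^{a/2},t^{a/2}]$ such that $1/\ell$ is an integer. Let $f$ be the indicator of an interval $I$ of length $\ell$, and let $g$ be a continuous probability density on $\T^{d-1}$. We claim that the dual solution associated with $\varphi=fg$ satisfies
\begin{equation}\label{e:claim}
  \bigl[\|\psi_0\|_{\dot H^\theta}\bigr]_{2p}\lesssim Q\,t^{\frac a4}\,t^{\frac{1-2\sigma}4}.
\end{equation}
We use Minkowski's inequality to move the norm $[\cdot]_{2p}$ inside $\EB$ and inside $L^2$ norms. By \eqref{e:R} and Lemma~\ref{l:dual}(1),
\begin{equation}\label{e:l2}
  \bigl[\|f\circ\Phi_t\|\bigr]_{2p}\lesssim Qt^{\frac a4},
  \qquad
  \bigl[\|\psi_0(\cdot,y)\|\bigr]_{2p}\lesssim Qt^{\frac a4}P_tg(y).
\end{equation}
The first bound also holds for $\Phi'_t$.

\smallskip\noindent\textsl{Case 1: $\theta\leq0$.}
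The operator $J=(1-\Delta_y)^{\theta/2}$ preserves positivity, and $\|\psi_0\|_{\dot H^\theta}\lesssim\|J\psi_0\|_{L^2}$. So \eqref{e:l2} bounds the left--hand side of \eqref{e:claim} by a multiple of $Qt^{a/4}\|JP_tg\|_{L^2}$. Since $|\hat g|\leq1$ and $2\theta+d-1=2\sigma-1>0$,
\[
  \|JP_tg\|_{L^2}^2\lesssim\sum_{j\in\Z^{d-1}}(1+|j|^2)^\theta\e^{-8\pi^2t|j|^2}\lesssim t^{\frac{1-2\sigma}2}.
\]

\smallskip\noindent\textsl{Case 2: $\theta>0$.}
Let $\delta\in\R^{d-1}$. The second term in Lemma~\ref{l:dual}(3) vanishes unless $S>t$. Therefore \eqref{e:R} and \eqref{e:l2} give
\begin{align*}
  \bigl[\|\psi_0(\cdot,y+\delta)-\psi_0(\cdot,y)\|\bigr]_{2p}
  &\lesssim Q\,\EB\bigl[(S\wedge\tfrac t2)^{\frac a4}\bigl(g(Y_t)+g(Y'_t)\bigr)\bigr]\\
  &=Q\,\EB\bigl[(S\wedge\tfrac t2)^{\frac a4}\bigl(P_{t/2}g(Y_{t/2})+P_{t/2}g(Y'_{t/2})\bigr)\bigr],
\end{align*}
by the Markov property at time $t/2$. The variables $S$, $Y-y$ and $Y'-y$ do not depend on $y$. Taking the $L^2$ norm in $y$ and using \eqref{e:mirror}, we obtain the bound
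\[
  Q|\delta|^{\frac a2}\|P_{t/2}g\|_{L^2}\lesssim Q|\delta|^{\frac a2}t^{-\frac{d-1}4}.
\]
By Lemma~\ref{l:dual}(2), the same bound holds for increments in $x$ of size $|\delta|\leq1$. For $|\delta|\geq\sqrt t$ we use \eqref{e:l2} instead. Altogether, for every $\delta\in\R^d$,
\[
  \bigl[\|\psi_0(\cdot+\delta)-\psi_0\|_{L^2}\bigr]_{2p}
  \lesssim Q\,(|\delta|\wedge\sqrt t)^{\frac a2}\,t^{-\frac{d-1}4}.
\]
Since $0<2\theta<a$, formula \eqref{e:slobo} gives the bound $Qt^{\frac a4-\frac\theta2-\frac{d-1}4}$, which is \eqref{e:claim}.

\smallskip
We now apply \eqref{e:poincare} to $\int u(t)\varphi\,dz$, which has mean zero, and let $g$ tend to a Dirac mass. By Fatou's lemma,
\[
  \Bigl[\frac1\ell\int_Iu(t,x,y)\,dx\Bigr]_p\lesssim Q\,t^{-\frac a4+\frac{1-2\sigma}4}.
\]
The maximum in \eqref{e:grid} is taken over $1/\ell$ intervals, so it costs a factor $\ell^{-1/p}$. Hence
\[
  t^{1-\frac a2}[M(t,y)]_p\lesssim Q\,t^{\frac14(5-2\sigma-3a-\frac{2a}p)}+1\lesssim Q .
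\]
Thus $K\lesssim(1+K)^{1/2}$. As $K$ is finite, $K\lesssim1$.
\end{proof}

\subsection{Dependence on the datum}

\begin{proposition}\label{p:dep}
There are $\kappa\in(0,1)$ and $c>0$ such that the following holds for $t\in(0,1]$ and $k\neq0$. Let $\psi$ be the dual solution with $\psi(t)=e_{-k}$. Then
\begin{gather}
  \E\sum_j|j|^{2\kappa}|\phi_j|^2|\hat\psi_0(j)|^2\lesssim|k|^2,\label{e:tail}\\
  [\hat u(t,k)-\hat u_0(k)]_p\lesssim|k|\,t^\kappa\qquad\text{for every }p<\infty.\label{e:init}
\end{gather}
Moreover, if $|k_1|\leq ct^{-a/2}$ and $|k_\perp|\leq ct^{-1/2}$, then
\begin{equation}\label{e:lower}
  \E|\hat u(t,k)|^2\geq\tfrac14|\phi_k|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Write $e_{-k}=f(x)g(y)$ with $|f|=|g|=1$. Then $c_f\lesssim|k|^{1/2}$, and $g$ has Lipschitz constant at most $2\pi|k|$. Now \eqref{e:R} holds for every $p$ with $K\lesssim1$. So Lemma~\ref{l:dual} and \eqref{e:mirror} give
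\[
  \bigl[\|\psi_0(\cdot+\delta)-\psi_0\|_{L^2}\bigr]_p\lesssim|k|\,|\delta|^{\frac a2}
  \qquad\text{for }|\delta|\leq1 .
\]
Fix $\vartheta\in(\theta_+,\frac a2)$. Since $|\psi_0|\leq1$, \eqref{e:slobo} yields $[\|\psi_0\|_{\dot H^\vartheta}]_p\lesssim|k|$. This proves \eqref{e:tail} for $\kappa\leq\vartheta-\theta$.

By \eqref{e:fk} and \eqref{e:disp},
\[
  |\psi_0(x,y)-e_{-k}(x,y)|\leq2\pi\,\EB\bigl[|k_1|(R_t+|\beta_t|)+|k_\perp||B_t|\bigr],
\]
and therefore
\begin{equation}\label{e:close}
  \bigl[\|\psi_0-e_{-k}\|_{L^2}\bigr]_p\lesssim|k_1|t^{\frac a2}+|k_\perp|t^{\frac12}.
\end{equation}
Interpolating between $L^2$ and $\dot H^\vartheta$, we get
\[
  \bigl[\|\psi_0-e_{-k}\|_{\dot H^{\theta_+}}\bigr]_p\lesssim|k|\,t^{\frac a2(1-\theta_+/\vartheta)}.
\]
The variable $\hat u(t,k)-\hat u_0(k)$ has mean zero and derivative $\psi_0-e_{-k}$. So \eqref{e:init} follows from \eqref{e:poincare}, with $\kappa$ independent of $p$.

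Finally, Gaussian integration by parts gives
\[
  \E\bigl[\hat u(t,k)\,\overline{\xi_k}\bigr]=\phi_k\,\E\int e_k\psi_0\,dz .
\]
By \eqref{e:close}, the last expectation is within $\frac12$ of $1$ if $c$ is small. The Cauchy--Schwarz inequality gives \eqref{e:lower}.
\end{proof}

\section{Solutions below the threshold}

\subsection{Existence}

\begin{proof}[Proof of Theorem~\ref{t:exist}]
Fix $k\neq0$ and $t\in(0,1]$, and put $F_n=\hat u^n(t,k)$. By \eqref{e:init} this sequence is bounded in $L^2$. Let $F_{n,N}$ be the conditional expectation of $F_n$ given $(\xi_j)_{|j|\leq N}$. By \eqref{e:poincare} and \eqref{e:tail},
\begin{equation}\label{e:uv}
  [F_n-F_{n,N}]_2\lesssim|k|N^{-\kappa},
\end{equation}
uniformly in $n$. For fixed $N$, the $F_{n,N}$ are functions of a fixed finite set of Gaussian variables, and their gradients are bounded in $L^2$ by \eqref{e:tail}. Their Hermite expansions show that they form a relatively compact subset of $L^2$. By \eqref{e:uv}, the same is true of $(F_n)$. A diagonal argument and Lemma~\ref{l:tight} give a subsequence that converges in probability in $\Es$.

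Let $u$ be any limit. It is a smooth solution, and its law is invariant under translations. Proposition~\ref{p:apriori} and the bounds \eqref{e:init} and \eqref{e:lower} pass to the limit, by Fatou's lemma and uniform integrability.

\smallskip\noindent\textsl{Measurability.}
Let $\Lambda=\{j\neq0:\phi_j=0\}$. Using $|\hat\psi_0(j)|\leq1$ for $|j|\leq N$ and \eqref{e:tail} for $|j|>N$, we find
\[
  [F_n-\E_\Lambda F_n]_2^2\lesssim\sum_{j\in\Lambda,\,|j|\leq N}|\phi_j^n|^2+|k|^2N^{-2\kappa}.
\]
Let $n\to\infty$ and then $N\to\infty$. It follows that $u$ depends only on those $\xi_j$ for which $\phi_j\neq0$, that is, on $u_0$.

\smallskip\noindent\textsl{The initial condition.}
By \eqref{e:init}, $[\|u(t)-u_0\|_{H^{-d-3}}]_p\lesssim t^\kappa$. By the equation and Proposition~\ref{p:apriori}, $[\|\partial_tu(t)\|_{H^{-d-3}}]_p\lesssim t^{-2}$. Put $t_j=j^{-1/2}$, so that $t_j-t_{j+1}\lesssim t_j^3$. Then
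\[
  \Bigl[\sup_{t\in[t_{j+1},t_j]}\|u(t)-u_0\|_{H^{-d-3}}\Bigr]_p\lesssim j^{-\frac\kappa2}.
\]
For $p>2/\kappa$ the $p$--th powers are summable, and this proves (2).

\smallskip\noindent\textsl{The short time exponent.}
The number $a$ in \eqref{e:a} can be taken arbitrarily close to $\frac{5-2\sigma}3$. So Proposition~\ref{p:apriori} gives the upper bounds in (3).

For the lower bound, sum \eqref{e:lower} over the modes with $|k_1|\leq ct^{-a/2}$ and $\frac c2t^{-1/2}\leq|k_\perp|\leq ct^{-1/2}$. These modes satisfy $|k|\asymp t^{-1/2}$, since $a<1$. For non--degenerate data and small $t$ we obtain
\[
  \E[u(t,z)^2]=\sum_k\E|\hat u(t,k)|^2\gtrsim t^{-\frac a2-\frac{d-1}2-\theta}=t^{\frac12-\sigma-\frac a2}.
\]
As $a\uparrow\frac{5-2\sigma}3$, the exponent tends to $-\frac{1+2\sigma}3$.
\end{proof}

\subsection{Independence from the regularization}

The next lemma shows that noise of very high frequency is forgotten, although it is large in every critical norm.

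\begin{lemma}\label{l:gap}
Let $\sigma<\sigma_d$. There is $\Gamma>1$ with the following property. Let $\phi$ be finitely supported weights that satisfy \eqref{e:weights} and vanish for $N<|k|\leq N^\Gamma$. Let $h$ be the part of $u_0$ with frequencies $|k|\leq N$, and let $u$ and $v$ be the solutions with data $u_0$ and $h$. Then
\[
  \E\|u(t)-v(t)\|_{L^1}\lesssim N^{-1}\qquad\text{for all }t\geq N^{-1},
\]
with a constant that depends only on $d$, $\theta$ and $\lambda$.
\end{lemma}

\begin{proof}
Put $w(s)=\E[u(s)\mid h]$. The field $u_0-h$ is independent of $h$, and its law is invariant under translations. Hence translating $h$ has the effect of translating $w(s)$. The $L^1$ contraction gives
\[
  \|w(s,\cdot+\delta)-w(s)\|_{L^1}\leq\|h(\cdot+\delta)-h\|_{L^1},
\]
and so $\E\|\nabla w(s)\|_{L^1}\lesssim\E\|\nabla h\|_{L^1}\lesssim N^{1+\sigma}\leq N^4$.

Convolve $w(s)-h=\E[u(s)-u_0\mid h]$ with a mollifier whose Fourier transform is supported in $|k|\leq N^5$. The mollification error is $O(N^{4-5})$ in expected $L^1$ norm, and the remaining modes are controlled by \eqref{e:init}. Thus
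\[
  \E\|w(s)-h\|_{L^1}\lesssim N^{-1}+N^{5(d+1)}s^\kappa .
\]
Let $s_0=N^{-(5d+6)/\kappa}$. For $s\leq s_0$ the right--hand side is $O(N^{-1})$. The same argument, applied to the weights of $h$ alone, gives $\E\|v(s)-h\|_{L^1}\lesssim N^{-1}$ for $s\leq s_0$.

By the energy identity and Proposition~\ref{p:apriori}, there is a deterministic $s\in[s_0/2,s_0]$ such that $\E\|\nabla u(s)\|_{L^2}^2\lesssim s_0^{-3}$. We use this bound for the modes $|k|>L$. For the modes $|k|\leq L$ we use \eqref{e:uv}, with $N^\Gamma$ in place of $N$. This gives
\[
  \E\|u(s)-w(s)\|_{L^2}^2\lesssim L^{-2}s_0^{-3}+L^{d+2}N^{-2\kappa\Gamma}.
\]
Take $L=Ns_0^{-3/2}$, which is a fixed power of $N$. If $\Gamma$ is large enough, the right--hand side is $O(N^{-2})$. Hence $\E\|u(s)-v(s)\|_{L^1}\lesssim N^{-1}$, and the $L^1$ contraction extends this to all later times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:unique}]
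Let $v^N$ be the solution whose datum is the part of $u_0$ with $|k|\leq N$. Modify $\phi^n$ so that it equals $\phi$ for $|k|\leq N$ and vanishes for $N<|k|\leq N^\Gamma$. The $L^1$ contraction controls the effect of this change, and Lemma~\ref{l:gap} applies to the modified weights. For $t\geq1/N$ we get
\[
  \limsup_{n\to\infty}\E\|u^n(t)-v^N(t)\|_{L^1}
  \lesssim\frac1N+\Bigl(\sum_{N<|k|\leq N^\Gamma}|\phi_k|^2\Bigr)^{\frac12}.
\]
By \eqref{e:gap}, the right--hand side tends to zero along some sequence $N\to\infty$. So $u^n(t)$ is a Cauchy sequence for every $t>0$. Its limit is the limit of $v^N(t)$ along that sequence, which does not involve the regularization. Lemma~\ref{l:tight} gives the convergence in $\Es$.
\end{proof}

\section{Beyond the threshold}\label{s:beyond}

The average $\bar u$ evolves by the heat equation and acts on $u-\bar u$ as a shear flow. When $\sigma\geq\frac52$, this shear is occasionally strong enough, at arbitrarily small times, to spread the characteristics over the whole circle.

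Fix $t\in(0,1]$ and a smooth real test function $\varphi$ with $\bar\varphi=0$. Let $\psi$ be the dual solution, and put
\[
  V=\sup_y\int_\T|\partial_x\varphi|\,dx,
  \qquad
  O(s,y)=\sup_{x,x'}|\psi(s,x,y)-\psi(s,x',y)| .
\]
By \eqref{e:fk}, each function $\psi(s,\cdot,y)$ has total variation at most $V$. In particular $O\leq V$.

\subsection{Mixing in one step}

\begin{lemma}\label{l:mix}
Let $0<s\leq t/2$, $\rho\in(0,1]$ and $\tau=\rho s$. Put
\[
  \mathcal T=\EB\Bigl|\int_0^\tau\bigl(\bar u(s+r,y+B_r)-\bar u(s,y)-\nabla\bar u(s,y)\cdot B_r\bigr)\,dr\Bigr| .
\]
Then, with a universal constant,
\[
  O(s,y)\lesssim V\Bigl(\frac1{|\nabla\bar u(s,y)|\,\tau^{3/2}}+(\rho+\mathcal T)^{\frac12}\Bigr).
\]
\end{lemma}

\begin{proof}
Start the diffusion from $(x,y)$ at time $s$, and let $X$ be its first component at time $s+\tau$. Since $|u-\bar u|\leq1/s$ on this time interval,
\[
  X=x+\beta_\tau+\tau\bar u(s,y)+\nabla\bar u(s,y)\cdot\int_0^\tau B_r\,dr+\zeta,
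  \qquad\EB|\zeta|\leq\rho+\mathcal T .
\]
Given $(\beta_\tau,B_\tau)$, the variable $X-\zeta$ is Gaussian with standard deviation $\varsigma=|\nabla\bar u(s,y)|\tau^{3/2}/\sqrt6$. Its projection on $\T$ has a density within $1/\varsigma$ of $1$. So, for every $\eta>0$, the conditional probability that $X$ falls in an arc differs from the length of the arc by at most
\[
  \varsigma^{-1}+2\eta+\PB\bigl[|\zeta|>\eta\mid\beta_\tau,B_\tau\bigr].
\]
We have $\psi(s,x,y)=\EB\,\psi(s+\tau,X,y+B_\tau)$. Condition on $(\beta_\tau,B_\tau)$ and integrate by parts in the variable $X$, using the bound $V$ on the total variation. The result is
\[
  \bigl|\psi(s,x,y)-\EB\,\bar\psi(s+\tau,y+B_\tau)\bigr|
  \leq V\Bigl(\frac1\varsigma+2\eta+\frac{\rho+\mathcal T}\eta\Bigr).
\]
The quantity subtracted on the left does not depend on $x$. Choose $\eta=(\rho+\mathcal T)^{1/2}$.
\end{proof}

\subsection{Loss of the initial condition}

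\begin{proof}[Proof of Theorem~\ref{t:sharp}]
The averages $\bar u^n(t)=\e^{t\Delta}\bar u_0^n$ converge to $\e^{t\Delta}\bar u_0$. By Lemma~\ref{l:tight}, it suffices to show that $F=\int u^n(t)\varphi\,dz$ tends to zero in $L^2$, for $t$ and $\varphi$ as above. We drop the index $n$.

Let $\Lambda=\{j:j_1\neq0\}$. Translations in $x$ fix the variables $\xi_j$ with $j\notin\Lambda$, and preserve the law of the others. So $\E_\Lambda u$ does not depend on $x$, and $\E_\Lambda F=0$. Since $\theta\leq0$, \eqref{e:poincare} gives
\begin{equation}\label{e:reduce}
  \E F^2\lesssim\E\|\psi_0-\bar\psi_0\|_{L^2}^2\leq V\sup_y\E\,O(0,y).
\end{equation}

Put $A(s)=s^{(5-2\sigma)/4}$. Since $\sigma\geq\frac52$, we have $A(s)\geq1$ for $s\leq1$. Summing the Fourier series, we see that the derivatives of $\bar u(s,\cdot)$ of order $l=1,2$ are centred Gaussian variables with variance
\[
  \lesssim s^{\frac12-\sigma-l}=A(s)^2s^{-2-l}.
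\]
By non--degeneracy, the matching lower bound holds for $\partial_{y_1}\bar u(s,y)$, for each fixed $s\leq1$ and all large $n$. The constant in this lower bound does not depend on $s$. Similarly, the covariance of $\partial_{y_1}\bar u(s,y)$ and $\partial_{y_1}\bar u(s',y')$ is $O((s+s')^{-1/2-\sigma})$, uniformly in $y$ and $y'$.

Let $m\geq8$, and put $s_i=\Theta^{-i}t$ for $1\leq i\leq m$. By the bounds above we can choose $\Theta\geq2$, independent of $m$, with the following property. For all large $n$ and all points $y_i$, the variables $\partial_{y_1}\bar u(s_i,y_i)$ have pairwise correlations at most $\frac12$. Let $G_i(y)$ be $\partial_{y_1}\bar u(s_i,y)$ divided by its standard deviation, which does not depend on $y$. Call the index $i$ \emph{good} if
\[
  G_i(Y_{s_i})\geq\tfrac12\sqrt{\log m}.
\]
Fix the Brownian path. By Slepian's lemma, the maximum of the $G_i(Y_{s_i})$ stochastically dominates $2^{-1/2}(Z_0+\max_{1\leq i\leq m}Z_i)$, where the $Z_i$ are independent standard Gaussian variables. So the probability that no index is good is at most some $\epsilon_m$, where $\epsilon_m\to0$ and $\epsilon_m$ does not depend on the path.

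Put $A_i=A(s_i)\sqrt{\log m}$ and $\rho_i=A_i^{-3/5}$. We apply Lemma~\ref{l:mix} at the point $(s_i,Y_{s_i})$ with $\rho=\rho_i$, and call $\mathcal T_i$ the corresponding remainder. If $i$ is good, then
\begin{equation}\label{e:good}
  |\nabla\bar u(s_i,Y_{s_i})|\,(\rho_is_i)^{\frac32}\gtrsim A_i\rho_i^{3/2}=A_i^{1/10}\geq(\log m)^{1/20}.
\end{equation}
By Taylor's formula and the heat equation, the variable
\[
  \bar u(s+r,y+b)-\bar u(s,y)-\nabla\bar u(s,y)\cdot b
\]
is centred Gaussian with standard deviation $\lesssim A(s)s^{-2}(r+|b|^2)$. Hence $[\mathcal T_i]_p\lesssim\sqrt p\,A(s_i)\rho_i^2$ for all $p\geq2$, with a constant independent of $p$ and of the path $Y$. With $p=\log m$ we obtain
\begin{equation}\label{e:rem}
  \E\max_i(\rho_i+\mathcal T_i)\lesssim\max_i\bigl(A_i^{-3/5}+A_i^{-1/5}\bigr)\lesssim(\log m)^{-1/10}.
\end{equation}

Let $T$ be the smallest time $s_i$ with $i$ good, and let $T=t$ if no index is good. For a fixed datum, $T$ is a stopping time of $Y$ and does not depend on $x$. Optional stopping gives $\psi_0(x,y)=\EB\,\psi(T,\Phi_T(x),Y_T)$, and therefore
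\[
  O(0,y)\leq\EB\,O(T,Y_T).
\]
Lemma~\ref{l:mix}, \eqref{e:good} and \eqref{e:rem} now yield
\[
  \limsup_{n\to\infty}\ \sup_y\E\,O(0,y)\lesssim V\bigl(\epsilon_m+(\log m)^{-1/20}\bigr).
\]
Let $m\to\infty$ and use \eqref{e:reduce}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCR} D. Bl\"omker, G. Cannizzaro, M. Romito, \emph{Random initial conditions for semi-linear PDEs}, arXiv:1707.04956.

\bibitem{Bou} J. Bourgain, \emph{Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996).

\bibitem{BT} N. Burq, N. Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations I: local theory}, Invent. Math. 173 (2008).

\bibitem{CC} S. Cao, S. Chatterjee, \emph{The Yang--Mills heat flow with random distributional initial data}, Comm. Partial Differential Equations 48 (2023).

\bibitem{CD} B. Castillo, A. Dunlap, \emph{McKean--Vlasov limits of scaling-critical reaction-diffusion equations with random initial data}, arXiv:2509.06260.

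\bibitem{CM1} I. Chevyrev, H. Mirsajjadi, \emph{Local well-posedness of subcritical non-linear heat equations with Gaussian initial data}, arXiv:2410.11638.

\bibitem{CM2} I. Chevyrev, H. Mirsajjadi, \emph{Subcritical non-linear heat equations via spectral gap}, arXiv:2608.28317.

\bibitem{CZD} M. Coti Zelati, T. D. Drivas, \emph{A stochastic approach to enhanced diffusion}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 22 (2021).

\bibitem{DMN} G. Da Prato, P. Malliavin, D. Nualart, \emph{Compact families of Wiener functionals}, C. R. Acad. Sci. Paris S\'er. I Math. 315 (1992).

\bibitem{DNY} Y. Deng, A. R. Nahmod, H. Yue, \emph{The probabilistic scaling paradigm}, Vietnam J. Math. 52 (2024).

\bibitem{Dix} D. B. Dix, \emph{Nonuniqueness and uniqueness in the initial-value problem for Burgers' equation}, SIAM J. Math. Anal. 27 (1996).

\bibitem{EVZ} M. Escobedo, J. L. V\'azquez, E. Zuazua, \emph{A diffusion-convection equation in several space dimensions}, Indiana Univ. Math. J. 42 (1993).

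\bibitem{GRZ} S. Gabriel, T. Rosati, N. Zygouras, \emph{The Allen--Cahn equation with weakly critical random initial datum}, Probab. Theory Related Fields 192 (2025).

\bibitem{GM} G. Grinstein, S.-K. Ma, \emph{Roughening and lower critical dimension in the random-field Ising model}, Phys. Rev. Lett. 49 (1982).

\bibitem{HLR} M. Hairer, K. L\^e, T. Rosati, \emph{The Allen--Cahn equation with generic initial datum}, arXiv:2201.08426.

\bibitem{HK} T. Hwa, M. Kardar, \emph{Dissipative transport in open systems: an investigation of self-organized criticality}, Phys. Rev. Lett. 62 (1989).

\bibitem{LOTT} P. Linares, F. Otto, M. Tempelmayr, P. Tsatsoulis, \emph{A diagram-free approach to the stochastic estimates in regularity structures}, Invent. Math. 237 (2024).

\bibitem{LR} T. Lindvall, L. C. G. Rogers, \emph{Coupling of multidimensional diffusions by reflection}, Ann. Probab. 14 (1986).

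\bibitem{NPS} A. R. Nahmod, N. Pavlovi\'c, G. Staffilani, \emph{Almost sure existence of global weak solutions for supercritical Navier--Stokes equations}, SIAM J. Math. Anal. 45 (2013).

\bibitem{PY} C. Piernot, K. Ying, \emph{Central limit theorem for the Allen--Cahn equation with supercritical random initial conditions}, arXiv:2604.08623.

\bibitem{Pis} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, in Probability and Analysis, Lecture Notes in Math. 1206, Springer, 1986.

\end{thebibliography}
\end{document}
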